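# An exact zero–one law for uniform multiplicative Diophantine approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m+n\ge3$ and let $\psi$ be any non-increasing positive function. We give an integral test that decides whether almost every or almost no real $m\times n$ matrix is multiplicatively $\psi$-Dirichlet. This completes the Khintchine-type theorem of Bandi, Fregoli and Kleinbock, and determines the almost sure rate in the uniform Littlewood problem. For example, almost every $(Y_1,Y_2)\in\mathbb R^2$ satisfies
$$\limsup_{T\to\infty}\ \frac{T\log T}{\log\log T}\ \min_{1\le q<T}\|qY_1\|\,\|qY_2\|=\frac{\zeta(3)}4 .$$
The proof adapts an argument of Pawelec and Urbański on long hitting times to a higher-rank diagonal action.

## 1. Introduction

Fix $m,n\ge1$ with $d=m+n\ge3$, and put $k=d-2$. For $x\in\mathbb R$, let $\|x\|$ be the distance to the nearest integer. For $y\in\mathbb R^n$, let $\Pi_+(y)=\prod_j\max(1,|y_j|)$. For a real $m\times n$ matrix $Y$ with rows $Y_i$, and for $T>1$, put
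$$M_Y(T)=\min\Big\{\prod_{i=1}^m\|Y_iq\| \;:\; q\in\mathbb Z^n\setminus\{0\},\ \Pi_+(q)<T\Big\}.$$
Following [BFK], the set of *multiplicatively $\psi$-Dirichlet* matrices is
$$D^\times(\psi)=\{Y:\ M_Y(T)<\psi(T)\text{ for all sufficiently large }T\}.$$
We regard $Y$ as a point of $\Omega=(\mathbb R/\mathbb Z)^{m\times n}$, with Lebesgue probability measure $\mathbb P$ and expectation $\mathbb E$. The problem is to determine $\mathbb P(D^\times(\psi))$.

### Previous results

If "all sufficiently large $T$" is replaced by "an unbounded set of $T$", the answer is classical, and is due to Gallagher [G] and Sprindžuk [Sp]. For the uniform problem with maximum norms in place of products, zero–one laws were obtained by Kleinbock–Wadleigh [KW], Kleinbock–Strömbergsson–Yu [KSY] and Strömbergsson–Yu [SY].

The uniform multiplicative problem was introduced by Bandi, Fregoli and Kleinbock. They proved [BFK, §1.2] that
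$$\mathbb P(D^\times(\psi))=\begin{cases}1&\text{if }\psi(T)=T^{-1}(\log T)^{-b}\text{ with }b<k,\\ 0&\text{if }\psi(T)=o\big(T^{-1}(\log T)^{-k}\big).\end{cases}$$
To my knowledge these are the best previous results. They leave a gap of a factor $(\log T)^\varepsilon$, and they do not decide the critical exponent $b=k$.

The same paper asked whether $TM_Y(T)\to0$ for *every* $Y$. Schleischitz [Sc] disproved this uniform Littlewood conjecture for pairs. Shulga [Sh] showed that the counterexamples have positive Hausdorff dimension, and Neckrasov, Wu and Yang [NWY] showed that they have full dimension. These results concern a null set.

Björklund and Gorodnik [BG2] proved Poisson and Weibull limit laws for related minima taken over sparse families of boxes. The minimum $M_Y(T)$ involves a family that is not sparse, and an integral test requires estimates far into the tail of its distribution.

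### New results

Put
$$\kappa=\frac{2^{d-1}}{(m-1)!\,(n-1)!\,\zeta(d)},\qquad \lambda_\psi(T)=\kappa\,T\psi(T)(\log T)^{k}.$$

**Theorem 1.** *Let $\psi:(1,\infty)\to(0,\infty)$ be non-increasing. Then $D^\times(\psi)$ has full measure if*
$$\int_2^\infty\big(1+\lambda_\psi(T)\big)\,e^{-\lambda_\psi(T)}\,\frac{dT}{T}<\infty,$$
*and measure zero if the integral diverges.*

**Corollary 2.** *For almost every $Y$,*
$$\limsup_{T\to\infty}\frac{T(\log T)^{m+n-2}}{\log\log T}\,M_Y(T)=\frac{(m-1)!\,(n-1)!\,\zeta(m+n)}{2^{m+n-1}}.$$
*In particular, $D^\times\big(CT^{-1}(\log T)^{-k}\big)$ is null for every $C>0$.*

Indeed, if $\lambda_\psi(T)=b\log\log T$ for large $T$, with $b>0$, then $\psi$ is eventually decreasing and the integral converges exactly when $b>1$. The test also detects lower-order terms. Writing $\log_r$ for the $r$-fold iterated logarithm, the choice $\lambda_\psi=\log_2T+2\log_3T+b\log_4T$ gives full measure exactly when $b>1$.

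The test has the form of the Robbins–Siegmund criterion for maxima of independent random variables [RS, K]. See [HKKP] for versions of that criterion for maps.

Theorem 1 rests on the following distributional result. Put
$$\Phi_Y(s)=\kappa e^ss^kM_Y(e^s),\qquad E(s,\lambda)=\{Y:\Phi_Y(s)\ge\lambda\}.$$

**Theorem 3.** *There is $c=c(m,n)\in(0,1)$ such that the following hold as $s\to\infty$.*

*(a) Uniformly for $0<\lambda\le(1+c)\log s$,*
$$\mathbb P(E(s,\lambda))=(1+o(1))e^{-\lambda}.$$

*(b) Uniformly for $s'\ge s$, $1\le\lambda\le2\log s$ and $1\le\lambda'\le2\log s'$,*
$$\mathbb P\big(E(s,\lambda)\cap E(s',\lambda')\big)\le(1+o(1))\exp\big(-\lambda-\lambda'+\lambda'e^{s-s'}\big).$$

In particular, $\kappa T(\log T)^kM_Y(T)$ converges in distribution to a standard exponential variable.

### Method

A large value of $M_Y(T)$ is a long hitting time: the points $Yq$ are slow to enter the region $\{\prod_i\|x_i\|<\psi(T)\}$. Pawelec and Urbański [PU] produce long hitting times for expanding maps in two steps.

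1. They estimate the probability of no hit by a one-step recursion. The recursion discards the recent past and decouples the next hit from the distant past.
2. They apply this estimate at many almost independent scales.

We follow this plan. Our targets are indexed by a higher-rank diagonal group, and there is no Markov partition. We therefore order the targets by the scale at which they depend on one entry $Y_{ij}$, and call this ordering a *clock*. Decoupling comes from averaging over $Y_{ij}$ and applying Cauchy–Schwarz, a device taken from [BEG, BG1]. The recursion needs only single and double equidistribution.

Equidistribution fails for targets near the walls of the expanding cone. Their total probability can exceed $e^{-\lambda}$, so they cannot be discarded. For each such target we choose a clock for which it comes early, and use the targets that come later to gain a factor $e^{-c\lambda}$.

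**Conventions.** Implied constants depend only on $m,n$. So does $\delta\in(0,\frac12]$, which may decrease from one occurrence to the next. On vectors, $|\cdot|$ is the maximum norm. We write $\log^as=(\log s)^a$.

## 2. The space of lattices

Let $G=\mathrm{SL}_d(\mathbb R)$, let $X$ be the space of unimodular lattices in $\mathbb R^d=\mathbb R^m\times\mathbb R^n$, and let $\mu$ be its invariant probability measure. Put
$$\Lambda_Y=\{(Yq+p,\,q):p\in\mathbb Z^m,\ q\in\mathbb Z^n\},$$
$$\mathcal T=\{t\in[0,\infty)^d:t_1+\dots+t_m=t_{m+1}+\dots+t_d\},$$
$$a(t)=\mathrm{diag}(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_d}).$$
Write $\lfloor t\rfloor=\min_lt_l$ and $\Delta(t,t')=\min(\lfloor t\rfloor,\lfloor t'\rfloor,|t-t'|)$. For $i\le m$ and $j\le n$, let $u_{ij}(\tau)$ be the elementary unipotent matrix with entry $\tau$ in position $(i,m+j)$.

For a bounded Borel set $B=-B\subset\mathbb R^d$, let $N_B(\Lambda)$ be the number of pairs $\pm w$ of primitive vectors of $\Lambda$ in $B$. Put
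$$v(B)=\frac{\operatorname{vol}B}{2\zeta(d)},\qquad\mathcal H(B)=\{\Lambda:N_B(\Lambda)\ge1\},\qquad H(B)=\{Y:\Lambda_Y\in\mathcal H(B)\}.$$
Note that $g\mathcal H(B)=\mathcal H(gB)$ for $g\in G$.

We use three known results.

**Mean values** (Siegel [Si], Rogers [R]). Since $d\ge3$,
$$\int N_B\,d\mu=v(B),\qquad\int N_BN_{B'}\,d\mu=v(B)v(B')+v(B\cap B').$$
It follows that
$$v(B)-v(B)^2\le\mu(\mathcal H(B))\le v(B),\qquad \mu(\mathcal H(B)\cap\mathcal H(B'))\le v(B)v(B')\ \text{ if }B\cap B'=\emptyset. \tag{2.1}$$

In the next two results, $\varphi,\varphi'\in C_c^\infty(X)$ and $\ell$ is a fixed large integer. The $C^\ell$ norm is defined using a fixed basis of the Lie algebra of $G$.

**Mixing** (see [KM1, §2.4]).
$$\int\varphi(\Lambda)\varphi'(u_{ij}(\tau)\Lambda)\,d\mu=\mu(\varphi)\mu(\varphi')+O\big(\max(1,|\tau|)^{-\delta}\|\varphi\|_{C^\ell}\|\varphi'\|_{C^\ell}\big). \tag{2.2}$$

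**Single and double equidistribution** ([KM2]; [BG1, Theorem 1.1] with $r=1,2$). For $t,t'\in\mathcal T$,
$$\mathbb E\,\varphi(a(t)\Lambda_Y)=\mu(\varphi)+O\big(e^{-\delta\lfloor t\rfloor}\|\varphi\|_{C^\ell}\big), \tag{2.3}$$
$$\mathbb E\big[\varphi(a(t)\Lambda_Y)\varphi'(a(t')\Lambda_Y)\big]=\mu(\varphi)\mu(\varphi')+O\big(e^{-\delta\Delta(t,t')}\|\varphi\|_{C^\ell}\|\varphi'\|_{C^\ell}\big). \tag{2.4}$$

We need these estimates for indicator functions. Let $\mathcal O_\varepsilon$ be the open $\varepsilon$-ball about the identity for a right-invariant Riemannian metric on $G$. For a Borel set $\mathcal A\subset X$, let $\partial_\varepsilon\mathcal A$ be the set of $\Lambda$ such that $\mathcal O_\varepsilon\Lambda$ meets both $\mathcal A$ and its complement. For $K\ge1$, call $\mathcal A$ *$K$-regular* if $\mu(\partial_\varepsilon\mathcal A)\le K\varepsilon$ for all $\varepsilon>0$.

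Suppose that $\mathcal A$ is $K$-regular and $\mathcal A'$ is $K'$-regular. Then $X\setminus\mathcal A$ is $K$-regular and $\mathcal A\cap\mathcal A'$ is $(K+K')$-regular. Also $g\mathcal A$ is $O(K\|g\|_{\rm op}\|g^{-1}\|_{\rm op})$-regular, because conjugation by $g^{-1}$ has Lipschitz constant $O(\|g\|_{\rm op}\|g^{-1}\|_{\rm op})$.

**Lemma 4.** *Estimates (2.2), (2.3) and (2.4) hold for indicators of $K$-regular sets, with respective errors $O(K|\tau|^{-\delta})$, $O(Ke^{-\delta\lfloor t\rfloor})$ and $O(Ke^{-\delta\Delta(t,t')})$.*

*Proof.* Let $\mathcal A$ be $K$-regular and let $0<\varepsilon\le1$. Choose a compact set $C\subset\mathcal A\setminus\partial_\varepsilon\mathcal A$ with $\mu(C)\ge\mu(\mathcal A)-2K\varepsilon$. Convolve $1_C$ with a standard smooth probability density supported in $\mathcal O_\varepsilon$. This gives $\varphi\in C_c^\infty(X)$ with
$$0\le\varphi\le1_{\mathcal A},\qquad\mu(\varphi)\ge\mu(\mathcal A)-2K\varepsilon,\qquad\|\varphi\|_{C^\ell}\ll\varepsilon^{-\ell}.$$
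Do the same for $\mathcal A'$. By (2.4),
$$\mathbb P\big(a(t)\Lambda_Y\in\mathcal A,\ a(t')\Lambda_Y\in\mathcal A'\big)\ge\mu(\mathcal A)\mu(\mathcal A')-O\big(K\varepsilon+\varepsilon^{-2\ell}e^{-\delta\Delta(t,t')}\big).$$
Taking $\varepsilon=e^{-\delta\Delta(t,t')/(2\ell+1)}$ gives the required lower bound. The same bound holds when either set, or both, is replaced by its complement. The four probabilities sum to $1$, so the upper bound follows. The other two estimates are proved in the same way. ∎

Call a Borel set $D\subset\mathbb R^d$ *solid* if $w\in D$ and $|w'_l|\le|w_l|$ for all $l$ imply $w'\in D$. Finite unions, finite intersections and diagonal images of solid sets are solid.

**Lemma 5.** *If $B=D\setminus D'\subset[-1,1]^d$ with $D,D'$ solid, then $\mathcal H(B)$ is $O(1)$-regular.*

*Proof.* We may assume that $D,D'\subset[-1,1]^d$ and that $\varepsilon$ is small. If $\Lambda\in\partial_\varepsilon\mathcal H(B)$, there are $g,g'\in\mathcal O_\varepsilon$ and a primitive $w\in\Lambda$ with $gw\in B$ and $g'w\notin B$. Thus $w$ is at distance less than $\varepsilon'=O(\varepsilon)$ from both $D$ and its complement, or from both $D'$ and its complement.

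Let $F\subset[-2,2]^d$ be the set of points at distance less than $\varepsilon'$ from both $D$ and its complement. By (2.1), it suffices to show that $\operatorname{vol}F\ll\varepsilon$, since the same argument applies to $D'$. The set $F$ is invariant under sign changes of the coordinates.

Let $w\in F\cap[0,\infty)^d$, and choose $w'\notin D$ with $|w-w'|<\varepsilon'$. Put $\mathbf 1=(1,\dots,1)$. If $\tau\ge2\varepsilon'$, every point within $\varepsilon'$ of $w+\tau\mathbf 1$ has $l$-th coordinate at least $|w'_l|$ for every $l$. All these points lie outside $D$, so $w+\tau\mathbf 1\notin F$. Hence each line parallel to $\mathbf 1$ meets $F\cap[0,\infty)^d$ in a set of diameter $O(\varepsilon)$. Fubini's theorem finishes the proof. ∎

## 3. The probability of missing many targets

A *cell* is a pair $(B,t)$, where $t\in\mathcal T$ and $B$ is a difference of two solid sets, such that
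$$a(t)B\subset[-1,1]^d\qquad\text{and}\qquad|x|\le\tfrac12\ \text{ for all }(x,y)\in B.$$
The last condition ensures that every nonzero vector of $\Lambda_Y$ in $B$ has $q\ne0$. For fixed $q\ne0$, the point $Yq$ is uniform modulo $\mathbb Z^m$. So for Borel $F\subset\mathbb R^m$,
$$\mathbb E\,\#\{p\in\mathbb Z^m:Yq+p\in F\}=\operatorname{vol}F. \tag{3.1}$$

A *clock* is one of the functions $\alpha(t)=t_i+t_{m+j}$, where $i\le m$ and $j\le n$. Fix a clock for this section. Write $u=u_{ij}$, and let $\Theta_\tau:\Omega\to\Omega$ add $\tau$ to the entry $Y_{ij}$. This map preserves $\mathbb P$, and
$$a(t)\Lambda_{\Theta_\tau Y}=u(\tau e^{\alpha(t)})\,a(t)\Lambda_Y. \tag{3.2}$$

**Lemma 6.** *For every cell $(B,t)$, we have $\mathbb P\big(H(B)\,\triangle\,\Theta_\tau^{-1}H(B)\big)\ll|\tau|e^{\alpha(t)}$.*

*Proof.* Put $h=t_1+\dots+t_m$. The slice $B_q=\{x:(x,q)\in B\}$ is nonempty for at most $3^ne^h$ integer vectors $q$, and these satisfy $|q_j|\le e^{t_{m+j}}$. Each slice lies in $\prod_{l\le m}[-e^{-t_l},e^{-t_l}]$. It meets every line parallel to the basis vector $\mathbf e_i$ in at most two intervals. Hence
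$$\operatorname{vol}\big(B_q\,\triangle\,(B_q-\tau q_j\mathbf e_i)\big)\ll|\tau q_j|\,e^{t_i-h}\le|\tau|e^{\alpha(t)-h}.$$
Primitivity of $(Yq+p,q)$ depends only on $(p,q)$. Now apply (3.1) and sum over $q\neq0$. ∎

Let $S$ be a large parameter and put $L=\log^2S$. Call a cell *deep* if $\lfloor t\rfloor\ge L^4$. Say that an event is *determined by time $h$* if it is a Boolean combination of at most $3S^d$ events $H(B)$, taken over cells $(B,t)$ with $\alpha(t)\le h$. These cells need not be deep.

**Lemma 7.** *Let $(B,t)$ be a deep cell.*

*(i) If $W$ is determined by time $\alpha(t)-L$, then*
$$\mathbb P(W\cap H(B))=\mathbb P(W)\,\mu(\mathcal H(B))+O(e^{-\delta L}).$$

*(ii) Let $(B',t')$ be a deep cell with $B\cap B'=\emptyset$ and $\alpha(t)-L\le\alpha(t')\le\alpha(t)$. If $W$ is determined by time $\alpha(t)-L^4$, then*
$$\mathbb P(W\cap H(B)\cap H(B'))\le\mathbb P(W)\,v(B)v(B')+O(e^{-\delta L}).$$

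*Proof.* Let $f$ be the indicator of $H(B)$ in (i), and of $H(B)\cap H(B')$ in (ii). Choose numbers $J$ and $\beta$ as follows.

| Case | $J$ | $\beta$ |
|---|---|---|
| A: part (i) | $L/2$ | $\mu(\mathcal H(B))$ |
| B: part (ii), $\lvert t-t'\rvert\le L^2$ | $L^3$ | $\mu(\mathcal H(B)\cap\mathcal H(B'))$ |
| C: part (ii), $\lvert t-t'\rvert>L^2$ | $2L$ | $\mu(\mathcal H(B))\,\mu(\mathcal H(B'))$ |

In cases B and C, (2.1) gives $\beta\le v(B)v(B')$. It therefore suffices to prove that $\mathbb E[1_Wf]=\beta\,\mathbb P(W)+O(e^{-\delta L})$ in each case.

Put $\rho=e^{J-\alpha(t)}$ and $\bar f=\rho^{-1}\int_0^\rho f\circ\Theta_\tau\,d\tau$. We claim that
$$\mathbb E(\bar f-\beta)^2\ll e^{-\delta L}. \tag{3.3}$$
By invariance of $\mathbb P$,
$$\mathbb E\bar f=\mathbb Ef,\qquad\mathbb E\bar f^{\,2}=\rho^{-2}\int_0^\rho\!\!\int_0^\rho\mathbb E\big[f\cdot f\circ\Theta_{\tau_1-\tau_2}\big]\,d\tau_1d\tau_2.$$

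*Cases A and B.* Here $f(Y)=1_{\mathcal A}(a(t)\Lambda_Y)$, where $\mathcal A$ is respectively
$$\mathcal H(a(t)B)\qquad\text{or}\qquad\mathcal H(a(t)B)\cap a(t)a(t')^{-1}\mathcal H(a(t')B').$$
We have $\mu(\mathcal A)=\beta$. By Lemma 5, $\mathcal A$ is $K$-regular, with $K\ll1$ in case A and $K\ll e^{2L^2}$ in case B. For $|\tau|\le\rho$, the set $\mathcal A\cap u(-\tau e^{\alpha(t)})\mathcal A$ is $O(Ke^{2J})$-regular.

Use (3.2) and Lemma 4, applying first single equidistribution and then mixing. This gives $\mathbb Ef=\beta+O(Ke^{-\delta L^4})$ and
$$\mathbb E[f\cdot f\circ\Theta_\tau]=\beta^2+O\big(Ke^{2J-\delta L^4}+K|\tau e^{\alpha(t)}|^{-\delta}\big).$$
With $\tau=\tau_1-\tau_2$, the last term has average $O(Ke^{-\delta J})$. This proves (3.3) in both cases.

*Case C.* Here $f(Y)=1_{\mathcal A}(a(t)\Lambda_Y)1_{\mathcal A'}(a(t')\Lambda_Y)$, where $\mathcal A=\mathcal H(a(t)B)$ and $\mathcal A'=\mathcal H(a(t')B')$ are $O(1)$-regular. For $|\tau|\le\rho$, the sets
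$$\mathcal A\cap u(-\tau e^{\alpha(t)})\mathcal A\qquad\text{and}\qquad\mathcal A'\cap u(-\tau e^{\alpha(t')})\mathcal A'$$
are $O(e^{4L})$-regular. Also $\Delta(t,t')\ge L^2$. Double equidistribution and mixing give $\mathbb Ef=\beta+O(e^{-\delta L^2})$ and
$$\mathbb E[f\cdot f\circ\Theta_\tau]=\beta^2+O\big(e^{4L-\delta L^2}+|\tau e^{\alpha(t')}|^{-\delta}\big).$$
Since $\rho e^{\alpha(t')}\ge e^L$, averaging proves (3.3).

Finally, in every case Lemma 6 gives $\mathbb P(W\triangle\Theta_\tau^{-1}W)\ll S^de^{-L/2}\ll e^{-L/4}$ for $0\le\tau\le\rho$. Thus
$$\mathbb E[1_Wf]=\mathbb E[(1_Wf)\circ\Theta_\tau]=\mathbb E[1_W\cdot f\circ\Theta_\tau]+O(e^{-L/4}).$$
Average over $\tau\in[0,\rho]$, and apply (3.3) and Cauchy–Schwarz. ∎

We can now run a two-sided version of the recursion in [PU].

**Proposition 8.** *Let $(B_r,t^r)$, $1\le r\le N\le2S^d$, be deep cells with pairwise disjoint sets $B_r$. Put $v_r=v(B_r)$ and $V=\sum_rv_r$. Assume that $V\le L$ and that, for every closed interval $I$ of length $L^4$,*
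$$\sum_{r:\ \alpha(t^r)\in I}v_r\le\sigma:=S^{-1/3}. \tag{3.4}$$
*Let $W$ be $\Omega$, or a Boolean combination of at most $S^d$ events $H(B)$ over cells $(B,t)$ with $\alpha(t)\le\min_r\alpha(t^r)-L^4$. Then*
$$\mathbb P\Big(W\setminus\bigcup_rH(B_r)\Big)=\big(1+O(S^{-1/4})\big)\,\mathbb P(W)\,e^{-V}+O(S^{-10d}).$$

*Proof.* Order the cells so that $\alpha_r=\alpha(t^r)$ is non-decreasing. Put
$$H_r=H(B_r),\qquad W_r=W\setminus(H_1\cup\dots\cup H_r),\qquad\pi_r=\mathbb P(W_r),$$
with $W_0=W$. Define
$$r'=\#\{l:\alpha_l\le\alpha_r-L\},\qquad r''=\#\{l:\alpha_l\le\alpha_r-L^4\}.$$
Then $r''\le r'<r$ and $\sum_{r''<l\le r}v_l\le\sigma$. The events $W_{r'}$ and $W_{r''}$ are determined by times $\alpha_r-L$ and $\alpha_r-L^4$ respectively. Put $\theta=S^{-20d}$. For large $S$, any sum of at most $N$ error terms from Lemma 7 is at most $\theta^2$.

We have $\pi_{r-1}-\pi_r=\mathbb P(W_{r-1}\cap H_r)$, and
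$$W_{r-1}\cap H_r\ \subset\ W_{r'}\cap H_r\ \subset\ (W_{r-1}\cap H_r)\cup\bigcup_{r'<l<r}(W_{r''}\cap H_l\cap H_r).$$
Since $\pi_{r-1}\le\pi_{r'}\le\pi_{r''}$, Lemma 7 and (2.1) give
$$(1-\sigma)v_r\pi_{r-1}-\sigma v_r\pi_{r''}-\theta^2\ \le\ \pi_{r-1}-\pi_r\ \le\ v_r\pi_{r''}+\theta^2. \tag{3.5}$$

We compare $\pi_{r''}$ with $\pi_{r-1}$ by an induction like the one in the Lovász local lemma. Put $\tilde\pi_r=\pi_r+\theta$. We claim that
$$\tilde\pi_{r-1}\ge(1-3\sigma)\tilde\pi_{r''}. \tag{3.6}$$
This is trivial for $r=1$. Suppose that it holds for all indices $l<r$. Then $\tilde\pi_{l''}\le2\tilde\pi_{l-1}$, so the upper bound in (3.5) gives
$$\tilde\pi_{l-1}-\tilde\pi_l\le(2v_l+\theta)\tilde\pi_{l-1}.$$
Summing over $r''<l<r$ gives $\tilde\pi_{r''}-\tilde\pi_{r-1}\le(2\sigma+N\theta)\tilde\pi_{r''}\le3\sigma\tilde\pi_{r''}$. This proves (3.6).

Thus $\pi_{r''}=\pi_{r-1}+O(\sigma\pi_{r-1}+\theta)$. Substituting in (3.5), and using $v_r\le\sigma$, we obtain
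$$\pi_r=\pi_{r-1}\exp\big(-v_r+O(\sigma v_r)\big)+O(\theta).$$
The multipliers are at most $1$ for large $S$. Iteration gives $\pi_N=\pi_0\exp(-V+O(\sigma V))+O(N\theta)$, which proves the proposition. ∎

## 4. Proof of Theorem 3

Let $s$ be large and let $1/s\le\lambda\le2\log s$. All estimates below are uniform in this range. Part (a) for $\lambda<1/s$ follows from the case $\lambda=1/s$ by monotonicity.

### 4.1. The region and its cells

Put $\omega=\lambda/(\kappa e^ss^k)$ and
$$R=\Big\{(x,y):\ |x|\le\tfrac12,\ \prod_i|x_i|<\omega,\ \Pi_+(y)<e^s\Big\}.$$
This set is bounded and solid. If it contains a nonzero lattice vector, it therefore contains a primitive one. Hence
$$E:=E(s,\lambda)=\Omega\setminus H(R).$$
Integrating one coordinate at a time gives
$$\operatorname{vol}R=\Big(2^m\omega\sum_{l<m}\frac{\log^l(2^{-m}\omega^{-1})}{l!}\Big)\Big(2^ne^s\sum_{l<n}\binom{n-1}{l}\frac{s^l}{l!}\Big). \tag{4.1}$$
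The two factors are the volumes in $x$ and in $y$. Since $\log(1/\omega)=s+O(\log s)$, we have $v(R)=\lambda+O(s^{-1}\log^2s)$.

For $z\in\mathbb Z_{\ge0}^d$, define $Q_z$ by the inequalities
$$e^{-z_i-1}<|x_i|\le e^{-z_i}\quad(i\le m),\qquad e^{z_{m+j}-1}<|y_j|\le e^{z_{m+j}}\quad(j\le n),$$
omitting the lower bound on $|y_j|$ when $z_{m+j}=0$. Each $Q_z$ is a difference of two solid sets. The sets $B_z=Q_z\cap R$ partition $R$, apart from the points where some $x_i=0$. By (3.1), almost surely no nonzero vector of $\Lambda_Y$ is such a point of $R$.

Write $\xi=z_1+\dots+z_m$ and $\eta=z_{m+1}+\dots+z_d$. We consider only indices with $B_z\ne\emptyset$. These satisfy $e^{-\xi}<e^m\omega$ and $\eta<s+n$. Since $\omega e^s\ll s^{-k}\log s\to0$, we get
$$\eta<s+n<\xi,\qquad e^{\eta-\xi}\ll s^{-k}\log s. \tag{4.2}$$
Put $t^z=z+(\xi-\eta)\mathbf e_d\in\mathcal T$. Then $(B_z,t^z)$ is a cell. The side lengths of $Q_z$, together with (3.1), give
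$$v(B_z)+\mathbb P(H(B_z))\ll e^{\eta-\xi}. \tag{4.3}$$
We call $e^{\eta-\xi}$ the *weight* of $z$.

By (4.2), there are $O(r(s+r)^k)$ indices with $\xi-\eta=r$. So the indices with $\xi-\eta>\log^2s$ have total weight $O(s^{-10})$. Let $Z$ be the set of remaining indices. Then $\#Z\le s^d$, and on $Z$ we have
$$\xi,\eta=s+O(\log^2s),\qquad|t^z-z|\le\log^2s.$$

Let $f$ be a linear form outside the span of $\xi$ and $\eta$. Prescribing the values of $f,\xi,\eta$ leaves $O(s^{d-3})$ integer points in $[0,2s]^d$. There are $O(\log^4s)$ choices for $(\xi,\eta)$. By (4.2), each level set of $f$ in $Z$ therefore has weight $O(s^{-1}\log^5s)$.

Since $d\ge3$, no clock lies in the span of $\xi$ and $\eta$. So for every clock $\alpha$ and every interval $I$,
$$\sum_{z\in Z:\ \alpha(t^z)\in I}e^{\eta-\xi}\ll\big(|I|+\log^2s\big)\,s^{-1}\log^5s. \tag{4.4}$$
A coordinate $z_l$ lies in that span only if it equals $\xi$ or $\eta$, in which case $z_l\ge s/2$ on $Z$. So, putting $Z^\circ=\{z\in Z:\min_lz_l\ge\log^9s\}$, we have
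$$\sum_{z\in Z\setminus Z^\circ}e^{\eta-\xi}\ll s^{-1}\log^{14}s. \tag{4.5}$$

Let $R^\circ=\bigcup_{z\in Z^\circ}B_z$ and $E^\circ=\Omega\setminus H(R^\circ)$. Then
$$E\subset E^\circ,\qquad v(R\setminus R^\circ)=o(1),\qquad v(R^\circ)=\lambda+o(1).$$

### 4.2. The interior cells

Let $S\in[s,s^2]$. Then $L^4\le256\log^8s$, so the cells indexed by $Z^\circ$ are deep. By (4.3) and (4.4), for every clock, their sum in (3.4) is
$$O(s^{-1}\log^{13}s)\le\tfrac12S^{-1/3}. \tag{4.6}$$
Proposition 8 therefore applies to these cells, and to any subfamily of them. Take $S=s$ and $W=\Omega$. Since $e^{-\lambda}\ge s^{-2}$, we obtain
$$\mathbb P(E^\circ)=(1+o(1))e^{-\lambda}. \tag{4.7}$$

### 4.3. The boundary cells and part (a)

We first show that there is $c\in(0,1)$ such that, for every clock $\alpha(t)=t_i+t_{m+j}$,
$$\sum_{z\in Z^\circ:\ \alpha(t^z)\ge1.7s}v(B_z)\ge c\lambda-o(1). \tag{4.8}$$
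Consider the points satisfying
$$e^{-s/(20d)}\le|x_{i'}|\le\tfrac12\quad(i'\ne i),\qquad 1\le|y_{j'}|\le e^{s/(20d)}\quad(j'\ne j),$$
$$\prod_l|x_l|<\omega,\qquad\tfrac12e^s\le\prod_l|y_l|<e^s.$$
They have $|x_i|\le e^{-0.9s}$ and $|y_j|\ge e^{0.9s}$. So they lie in $R$, and every $B_z$ containing one of them has $\alpha(t^z)\ge1.7s$. Integrating first in $x_i$ and $y_j$ shows that their volume is $\gg\omega e^ss^k\gg\lambda$. Since $v(R\setminus R^\circ)=o(1)$, this proves (4.8).

Now fix $z\in Z\setminus Z^\circ$. Choose $i$ to minimize $z_i$, and $j$ to minimize $z_{m+j}$. Since $\frac1m+\frac1n\le\frac32$, the corresponding clock satisfies
$$\alpha(t^z)\le\frac\xi m+\frac\eta n+\log^2s\le1.6s.$$
Apply Proposition 8 with this clock, with $S=s$ and $W=H(B_z)$, to the cells in (4.8). We obtain
$$\mathbb P(H(B_z)\cap E^\circ)\ll e^{-c\lambda}\,\mathbb P(H(B_z))+s^{-10d}.$$
Sum over $z\in Z\setminus Z^\circ$ using (4.3) and (4.5), and add the contribution of the indices outside $Z$. This gives
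$$\mathbb P(E^\circ\setminus E)\ll e^{-c\lambda}s^{-1}\log^{14}s+s^{-10}.$$
If $\lambda\le(1+c)\log s$, then $e^{(1-c)\lambda}\le s^{1-c^2}$, so
$$e^{\lambda}\,\mathbb P(E^\circ\setminus E)\ll s^{-c^2}\log^{14}s+s^{-8}=o(1).$$
Together with (4.7), this proves (a).

### 4.4. Two scales and part (b)

Use primes for the objects associated with $(s',\lambda')$. Put $S=s'$ and fix any clock. The exponential on the right of (b) is at least $S^{-4}$, so errors $O(S^{-10d})$ are harmless. It suffices to bound $\mathbb P(E^\circ\cap E'^\circ)$.

*Suppose that $s'\le s^2$.* For $z\in Z^\circ\cup Z'^\circ$, the set $Q_z\cap(R^\circ\cup R'^\circ)$ is the intersection of $Q_z$ with one of the solid sets $R$, $R'$, $R\cup R'$. The vector $t^z$ depends only on $z$. These sets therefore form disjoint deep cells, and (4.6) at the two scales gives (3.4). Proposition 8 applies with $W=\Omega$ and
$$V=v(R^\circ\cup R'^\circ)\ge\lambda+\lambda'-v(R\cap R')-o(1).$$
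Points of $R\cap R'$ satisfy $\prod_i|x_i|<\omega'$ and $\Pi_+(y)<e^s$. So (4.1) gives
$$v(R\cap R')\le e^{s-s'}v(R')=\lambda'e^{s-s'}+o(1).$$
This proves (b) in this case.

*Suppose that $s'>s^2$.* All cells defining $E^\circ$ have $\alpha(t^z)\le3s\le3\sqrt S$. Apply Proposition 8 with $W=E^\circ$ to the cells of $R'^\circ$ with $\alpha(t^z)\ge4\sqrt S$. By (4.4) at scale $s'$, the omitted cells have total weight $O(S^{-1/2}\log^5S)$. Thus $V=\lambda'+o(1)$, and
$$\mathbb P(E^\circ\cap E'^\circ)\le(1+o(1))\,\mathbb P(E^\circ)\,e^{-\lambda'}+O(S^{-10d}).$$
Now (4.7) gives (b). ∎

## 5. Proof of Theorem 1

Put
$$\lambda(s)=\lambda_\psi(e^s),\qquad\lambda_+(s)=(1+c)\log s,\qquad\gamma(x)=(1+x)e^{-x}.$$
The function $\gamma$ is decreasing on $[0,\infty)$, and $\int^\infty\gamma(\lambda_+(s))\,ds<\infty$. The integral in Theorem 1 is $\int^\infty\gamma(\lambda(s))\,ds$. Moreover, $Y\in D^\times(\psi)$ exactly when $\Phi_Y(s)<\lambda(s)$ for all large $s$.

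### 5.1. Convergence

Since $\psi$ and $M_Y$ are non-increasing, both $f=\lambda$ and $f=\Phi_Y$ satisfy
$$f(s')\le e^{2(s'-s)}f(s)\qquad(d\le s\le s'). \tag{5.1}$$
So does $\lambda_+$. Replacing $\lambda$ by $\min(\lambda,\lambda_+)$ preserves (5.1) and convergence of the integral, and strengthens the conclusion. We may therefore assume that $\lambda\le\lambda_+$.

By (5.1),
$$\gamma(e^2\lambda(s))\le\int_s^{s+1}\gamma(\lambda(s'))\,ds'\to0,$$
so $\lambda(s)\to\infty$. Fix a large $s_0$ such that $\lambda(s)\ge20$ for $s\ge s_0$.

For positive integers $h,l$, let $I_{h,l}=[l/h,(l+1)/h)$. Call $(h,l)$ *active* if some $s\in I_{h,l}$ with $s\ge s_0$ satisfies $h\le\lambda(s)<h+1$. Every $s\ge s_0$ gives an active pair in this way. For such $s,h,l$, inequality (5.1) has two consequences.

First, $\Phi_Y(s)\ge\lambda(s)$ implies $\Phi_Y(l/h)\ge he^{-2/h}\ge h-2$. Thus
$$E(s,\lambda(s))\subset E(l/h,\,h-2).$$
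Since $h-2\le\lambda_+(s)-2\le\lambda_+(l/h)$, Theorem 3(a) shows that the event on the right has probability $O(e^{-h})$.

Second, $\lambda\le(h+1)e^{4/h}\le h+6$ throughout $I_{h,l+1}$. For fixed $h$, the number of active pairs is therefore at most
$$h\cdot\operatorname{Leb}\{s\ge s_0:\lambda(s)\le h+6\}.$$

It follows that
$$\sum_{(h,l)\text{ active}}\mathbb P\big(E(l/h,h-2)\big)\ll\int_{s_0}^\infty\sum_{h\ge\lambda(s)-6}he^{-h}\,ds\ll\int_{s_0}^\infty\gamma(\lambda(s))\,ds<\infty.$$
By Borel–Cantelli, for almost every $Y$ only finitely many active pairs have $Y\in E(l/h,h-2)$. For such $Y$, the set $\{s\ge s_0:\Phi_Y(s)\ge\lambda(s)\}$ is covered by finitely many intervals $I_{h,l}$. Hence $Y\in D^\times(\psi)$.

### 5.2. Divergence

Replacing $\lambda$ by $\max(\lambda,1)$ strengthens the conclusion. It preserves divergence, since $\gamma(\max(x,1))\ge\gamma(1)\gamma(x)$. So assume that $\lambda\ge1$. Put $\mathcal S=\{s\ge d:\lambda(s)\le\lambda_+(s)\}$. The integral of $\gamma(\lambda(s))$ over $[d,\infty)\setminus\mathcal S$ converges, so
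$$\int_{\mathcal S}\lambda(s)e^{-\lambda(s)}\,ds=\infty.$$

We use the second moment method. Fix $\varepsilon\in(0,1)$. Take $s_0$ so large that the terms $o(1)$ in Theorem 3 have absolute value at most $\varepsilon$ for $s\ge s_0$. Write $E_s=E(s,\lambda(s))$. For $s_1>s_0$, put
$$\mathcal N(Y)=\int_{\mathcal S\cap[s_0,s_1]}\lambda(s)1_{E_s}(Y)\,ds,\qquad\mathcal J=\int_{\mathcal S\cap[s_0,s_1]}\lambda(s)e^{-\lambda(s)}\,ds.$$
Theorem 3(a) gives $\mathbb E\mathcal N\ge(1-\varepsilon)\mathcal J$. We claim that
$$\mathbb E\mathcal N^2=\iint\lambda(s)\lambda(s')\,\mathbb P(E_s\cap E_{s'})\,ds\,ds'\le(1+\varepsilon)\mathcal J^2+O(\mathcal J). \tag{5.2}$$

By symmetry, consider pairs with $\lambda:=\lambda(s)\le\lambda':=\lambda(s')$, where $s$ and $s'$ may be in either order. Put $\tau=|s-s'|$. In either order, Theorem 3 gives
$$\mathbb P(E_s\cap E_{s'})\le(1+\varepsilon)\exp\big(-\lambda-\lambda'+\lambda'e^{-\tau}\big),\qquad\mathbb P(E_s\cap E_{s'})\le2e^{-\lambda'}. \tag{5.3}$$

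If $\tau\ge1$, use the first bound and the inequality $e^x\le1+xe^x$, with $x=\lambda'e^{-\tau}\le\lambda'/2$. Since $\lambda'^2e^{-\lambda'/2}$ is bounded,
$$\lambda\lambda'\,\mathbb P(E_s\cap E_{s'})\le(1+\varepsilon)\lambda\lambda'e^{-\lambda-\lambda'}+O\big(\lambda e^{-\lambda}e^{-\tau}\big).$$
All pairs with $\tau\ge1$ therefore contribute at most $(1+\varepsilon)\mathcal J^2+O(\mathcal J)$.

If $\tau<1$, take the geometric mean of the two bounds in (5.3), and use $1-e^{-\tau}\ge\tau/2$. This gives
$$\lambda\lambda'\,\mathbb P(E_s\cap E_{s'})\ll\lambda e^{-\lambda}\cdot\lambda'e^{-(\lambda'-\lambda)/2}\cdot e^{-\lambda\tau/4}\ll\lambda e^{-\lambda}\cdot\lambda e^{-\lambda\tau/4}.$$
For fixed $s$, the integral of $\lambda e^{-\lambda|s-s'|/4}$ over $s'\in\mathbb R$ equals $8$. These pairs contribute $O(\mathcal J)$, which proves (5.2).

By Cauchy–Schwarz,
$$\mathbb P(\mathcal N>0)\ge\frac{(1-\varepsilon)^2}{1+\varepsilon+O(1/\mathcal J)}.$$
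Let $s_1\to\infty$, so that $\mathcal J\to\infty$. The event that $Y\in E_s$ for a positive-measure set of $s\ge s_0$ then has probability at least $(1-\varepsilon)^2/(1+\varepsilon)$. This holds for all large $s_0$, and these events decrease as $s_0$ grows. Their intersection satisfies the same bound for every $\varepsilon$, so it has probability $1$.

Thus, for almost every $Y$, we have $\Phi_Y(s)\ge\lambda(s)$ for an unbounded set of $s$. Hence $D^\times(\psi)$ is null. ∎
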